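\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\bangle}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Index and topology of minimal hypersurfaces up to dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a closed manifold with positive Ricci curvature and dimension between four and eight, we bound the area and all Betti numbers of a closed embedded minimal hypersurface linearly by its Morse index. Up to dimension seven the index also bounds the total curvature linearly.
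\end{abstract}

\maketitle

\section{Introduction}
The \emph{Morse index} of a closed embedded minimal hypersurface $M^n\subset (N^{n+1},g)$ is the largest dimension of a space of normal vector fields $V$ on which
\[
\int_M |\nabla^\perp V|^2-(|A|^2+\Ric_N(\nu,\nu))|V|^2
\]
is negative definite. We write $|M|$ for the area. Our main result is the following.

\begin{theo}\label{theo:betti}
Let $3\le n\le 7$ and let $(N^{n+1},g)$ be closed with positive Ricci curvature. There is $C=C(N,g)$ such that every closed embedded minimal hypersurface $M\subset N$ satisfies, over any field $\mathbf F$,
\[
|M|+\sum_{i=0}^n b_i(M;\mathbf F)\le C\,(1+\ind(M)).
\]
\end{theo}

If $M$ is two-sided then $\ind(M)\geq1$, and the $1$ can be dropped. Schoen and Marques--Neves conjectured a linear bound for $b_1(M;\RR)$ \cite{Marques,Neves}, and Ambrozio--Carlotto--Sharp conjectured it for the sum of all Betti numbers \cite[\S1]{ACS}. Theorem \ref{theo:betti} proves the stronger conjecture up to ambient dimension eight. For $n\ge3$, the bound for $b_1$ has been verified for special ambient metrics \cite{Savo,ACS}, following a method of Ros \cite{Ros}. Caniato has recently treated $n=2$ \cite{Caniato}. For $n\le6$, Song \cite{Song} proved a linear bound for the total Betti number in any closed manifold, with a constant that depends on an upper bound for $|M|$; he conjectured that there are counterexamples in higher dimensions. See \cite{CKM,Edelen} for finiteness theorems under bounds on both area and index. The constant in Theorem \ref{theo:betti} must depend on $(N,g)$, by \cite{MRS}.

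The proof also controls the curvature.

\begin{theo}\label{theo:curv}
Under the hypotheses of Theorem \ref{theo:betti},
\begin{align*}
\int_M(1+|A|)^n&\le C\,(1+\ind(M))&&\text{if } n\le6,\\
\sup_{t>0}\ t^7\,|\{|A|>t\}|&\le C\,(1+\ind(M))&&\text{if } n=7.
\end{align*}
\end{theo}

Cheng--Tysk \cite{ChengTysk} bounded the index by the total curvature, so the two are comparable for $n\le 6$. Chodosh--Li \cite{CL} proved that complete two-sided stable minimal hypersurfaces in $\RR^4$ are flat, and that finite index is equivalent to finite total curvature there. The flatness theorem is now known up to $\RR^7$ \cite{CLMS,Mazet,HLW}. Theorem \ref{theo:curv} is a quantitative counterpart of these results in closed manifolds, although its proof does not use them.

The cases $n=6,7$ are the main point. The scale invariant estimate of Schoen--Simon--Yau \cite{SSY} for $\int|A|^n$ stops at $n=5$. For $n=7$ stability gives no curvature bound at all, and a stable piece of $M$ can carry topology at arbitrarily small scales.

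\begin{rema}
We use embeddedness and $\Ric_N>0$ in an essential way, and the constant $C$ is not effective. We prove nothing for $n\ge8$.
\end{rema}

\subsection{Idea of the proof}
Let $u(x)$ be the radius of the largest pair of balls that touch $M$ at $x$ from both sides without meeting $M$. Then $M$ is a single smooth graph at scale $u$. Call a point \emph{thin} if $u(1+|A|)$ is small nearby, and \emph{active} otherwise. At thin points $u$ behaves like a positive Jacobi field. Since $\Ric_N>0$, this bounds the mass
\[
\cM=\int_{\text{thin}}(1+|A|^2+|\nabla\log u|^2)\,u^{2-n}
\]
by the number of balls of radius $u$ needed to cover the active set. We call their centers \emph{nodes}. Nodes of a given size are separated in $N$, so they can be counted without an area bound.

All but $\eta\,\cM+C_\eta(1+\ind(M))$ nodes lie in a large stable region in which $\cM$ grows slowly. We blow up at such a node. The Bochner formula gives a Poincar\'e inequality on the limit, which forces the thin part to be negligible at infinity. On the other hand, stability makes thin sheets persist to all larger scales. Together these facts give a universal area bound. For $n\le6$ the limit is then flat, which is impossible at a node, and $\eta\,\cM$ can be absorbed. For $n=7$ the limit is asymptotic to a cone, and we count only the nodes at which $M$ is not conical.

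The differential inequality for $u$ refines the two-point computations of Andrews and Brendle \cite{Andrews,Brendle}. Lemma \ref{lemm:reach} is in the spirit of the volume bounds of Colding--Minicozzi \cite{CM}. The combination of stability with the Bochner formula comes from \cite{SY,CSZ}, and the iteration for the tilt from Bellettini \cite{Bellettini}. Counting unstable balls and removing conical regions follows Song \cite{Song}, and counting scales by density drops follows Cheeger--Naber \cite{CheegerNaber}.

\subsection{Organization of the paper}
Section \ref{sec:reach} studies $u$. Section \ref{sec:good} defines good nodes and counts the others. Section \ref{sec:blowup} contains the blow-up argument, and Section \ref{sec:proofs} proves the theorems. Appendix \ref{app} recalls the results on stable hypersurfaces that we use.

\section{The reach of an embedded minimal hypersurface}\label{sec:reach}
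Fix $N$ and $M$ as in Theorem \ref{theo:betti}. Put $I=\ind(M)$ and $v=(1+|A|^2)^{1/2}$. Constants $c,C$, and those implicit in $\lesssim$ and $\approx$, depend only on $N$ and on any subscripts. Balls and distances are taken in $N$. Fix a small dyadic $r_*$, well below the injectivity radius. In balls of radius comparable to $r_*$, the hypersurface $M$ is two-sided. Under a rescaling of the metric, $v$ is rescaled like $|A|$, so it tends to $|A|$ in blow-up limits.

Let $u_\pm(x)$ be the cut distances of $M$ along $\pm\nu(x)$, and let $u_0=\min\{u_+,u_-,r_*\}$. This is a positive continuous function on $M$.

\begin{lemm}\label{lemm:reach}
For $x\in M$, the set $M\cap B_{cu_0(x)}(x)$ is a single stable graph over a domain in $T_xM$, on which $|\nabla^kA|\lesssim_k u_0(x)^{-1-k}$.
\end{lemm}
\begin{proof}
Rescale so that $u_0(x)=1$. Let $r=d(\cdot,x)$, and let $h$ be the normal coordinate at $x$ in the direction $\nu(x)$. The two tangent balls give $|h|\lesssim r^2$ on $M\cap B_c(x)$. Set $q^2=r^2-2nh^2$. On $M$ we have $\Delta h=O(r)$, so
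\[
\tfrac12\Delta q^2=n-2n|\nabla h|^2+O(r^2),\qquad \nabla q=\nabla r+O(r).
\]
The ambient gradients of $r$ and $h$ are orthonormal up to $O(r)$. Hence $|\nabla q|^2\ge1-|\nabla h|^2-Cr$.

Let $V(t)$, $T(t)$, $P(t)$ be the integrals of $1$, $|\nabla h|^2$, $|\nabla q|^2$ over $\{q<t\}$. The coarea formula and the divergence theorem give
\[
0\le tP'\le(n+Ct)V-2nT,\qquad P\ge(1-Ct)V-T.
\]
For small $t$ these imply $V\le3P$, and then $tP'\le(n+Ct)P$. As $M$ is embedded, $t^{-n}P\to\omega_n$ when $t\to0$. Thus $P\le e^{Ct}\omega_nt^n$. The Caccioppoli inequality for $h$ gives $T(t)\lesssim t^2V(2t)\lesssim t^{n+2}$. Therefore $V(t)\le(1+Ct)\omega_nt^n$. Apply Allard's theorem \cite{Allard} at a fixed small $t$, then Schauder estimates, and shrink the ball to make the graph stable.
\end{proof}

The lemma and a packing argument in $N$ give
\begin{equation}\label{eq:pack}
u_0(y)\lesssim u_0(x)+d(x,y),\qquad |M\cap B_r(p)\cap\{u_0>\ell\}|\lesssim r^{n+1}/\ell\quad(\ell\le r\le r_*).
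\end{equation}
Fix $c_1$ so small that Lemma \ref{lemm:reach} applies on $B_{10c_1u_0(x)}(x)$ and $u_0\approx u_0(x)$ there. Define
\[
\tau(x)=u_0(x)\sup\{v(y):d_M(x,y)\le c_1u_0(x)\}.
\]
Elliptic estimates for Simons' equation give $u_0v+u_0^2|\nabla A|\lesssim\tau\lesssim1$. They also bound $\tau/u_0$ by the $L^2$ mean of $v$ over $B_{2c_1u_0}$. Consequently, for $p=2,4$ and $Y\subset M$,
\begin{equation}\label{eq:mean}
\int_Y(\tau/u_0)^p\lesssim\int_{Y'}v^p,\qquad Y'=M\cap\bigcup_{x\in Y}B_{2c_1u_0(x)}(x).
\end{equation}
A \emph{net} in $Y$ is a maximal subset whose balls $B_{c_1u_0(x)}(x)$ are disjoint. Each $y\in Y$ is within $Cu_0(y)$ of a net point at which $u_0\approx u_0(y)$. In particular $\int_Yu_0^{-n}$ is at most a constant times the size of a net.

\begin{lemm}\label{lemm:barrier}
Let $\delta$ be small. On the open set $\{\tau<\delta,\ u_+<3u_0\}$, the function $u_+$ is locally semiconcave and $|\nabla u_+|\lesssim1$. With $A=-\nabla\nu$ and $b_+=(\mathrm{Id}+2u_+A)^2$, almost everywhere on this set,
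\[
\tr(b_+\nabla^2u_+)\le-(|A|^2+\Ric_N(\nu,\nu))u_++C\delta\,(u_+v^2+|\nabla u_+|^2/u_+).
\]
\end{lemm}
\begin{proof}
Fix $x$ in this set and put $t=u_+(x)$, so that $tv+t^2|\nabla A|\lesssim\delta$. Let $\Phi(x',s)=\exp_{x'}(s\nu)$, $p=\Phi(x,t)$ and $T=\partial_s\Phi(x,t)$. Take normal coordinates on $M$ along principal directions $e_i$ at $x$, with principal curvatures $\lambda_i$, and transport the $e_i$ to $p$. Put $J_i=\partial_i\Phi$ and $Z_i=\nabla_{\partial_i}\partial_i\Phi$. Primes denote $\nabla_{\partial_s}$. At $s=t$,
\begin{gather*}
J_i=(1-t\lambda_i)e_i+O(t^2),\qquad J_i'=-\lambda_ie_i-t\Rm(e_i,T)T+O(t^2v),\\
\bangle{Z_i,T}=-\bangle{J_i,J_i'},\qquad Z_i-\bangle{Z_i,T}T=-t(\nabla_iA)e_i+O(t).
\end{gather*}
The first line follows from the Jacobi equation, and the third formula from $J_i\perp T$. For the last, use $Z_i(0)=\lambda_i\nu$, $Z_i'(0)=-(\nabla_iA)e_i-\lambda_i^2\nu+O(1)$, and $Z_i''=O(1/t)$, which comes from differentiating the Jacobi equation. Set $\kappa_i=1+2t\lambda_i$. Since $\tr A=0$ and $\Div A=O(1)$,
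\begin{equation}\label{eq:Z}
\sum_i\kappa_i^2Z_i=\big(3t|A|^2+t\Ric_N(\nu,\nu)+O(\delta tv^2)\big)T+W,\qquad W\perp T,\quad |W|\lesssim t+\delta|A|.
\end{equation}

The point $p$ is not focal along this geodesic. So a second geodesic of length $t$ joins a point $y\in M$ to $p$. Let $\xi$ be its unit tangent at $p$, and put $a=\bangle{\xi,T}$. On $M\cap B_{ct}(x)$ the curvature is at most $1/(10t)$, by Lemma \ref{lemm:reach}. This graph therefore meets $\partial B_t(p)$ only at $x$. Hence $d(x,y)\ge ct$ and $1-a\ge c$.

Let $D\ge d(\cdot,M)$ be a smooth function near $p$ with $D(p)=t$, so that $\nabla D(p)=\xi$. We choose it below. Define $\tilde u$ near $x$ by $D(\Phi(x',\tilde u))=\tilde u$. Since $a<1$, the function $\tilde u$ is smooth and $u_+\le\tilde u$, with equality at $x$. With $P_i=J_i+\tilde u_iT$, differentiation gives
\begin{equation}\label{eq:implicit}
(1-a)\tilde u_i=\bangle{\xi,J_i},\qquad (1-a)\tilde u_{ii}=\nabla^2D(P_i,P_i)+\bangle{\xi,Z_i}+2\tilde u_i\bangle{\xi,J_i'}.
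\end{equation}
The first identity does not depend on the choice of $D$. It yields $|\nabla\tilde u|\lesssim1$ and $|\xi+T|^2=2(1+a)\lesssim|\nabla\tilde u|^2$. It also says $\bangle{P_i,\xi}=\tilde u_i$. So the projections $P_i^\perp$ onto $\xi^\perp$ satisfy $\langle P_i^\perp,P_j^\perp\rangle=\bangle{J_i,J_j}$. Thus there is an orthonormal basis $e_i'$ of $\xi^\perp$ with
\[
\kappa_iP_i^\perp=(1+t\lambda_i)e_i'+O(t^2v^2).
\]

Now let $D(z)$ be the length of a curve from $M$ to $z$, in a smooth variation of the second geodesic. We choose the variation so that the normal field associated with $\kappa_iP_i$ is affine in a parallel frame, with values $e_i'$ at $y$ and $\kappa_iP_i^\perp$ at $p$. In the second variation of length, the boundary terms at $y$ sum to the mean curvature, which vanishes. Hence
\begin{equation}\label{eq:D}
\sum_i\kappa_i^2\nabla^2D(P_i,P_i)=t|A|^2-t\Ric_N(\xi,\xi)+O(\delta tv^2).
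\end{equation}
Combining \eqref{eq:Z}, \eqref{eq:implicit} and \eqref{eq:D}, we obtain
\begin{align*}
(1-a)\sum_i\kappa_i^2\tilde u_{ii}={}&(1+3a)t|A|^2-t\Ric_N(\xi,\xi)+at\Ric_N(\nu,\nu)\\
&+O\big(\delta tv^2+(t+\delta|A|)|\nabla\tilde u|+v|\nabla\tilde u|^2\big).
\end{align*}
Write $1+3a=-(1-a)+2(1+a)$, and use $\Ric_N(\xi,\xi)=\Ric_N(\nu,\nu)+O(t+|\nabla\tilde u|)$. All the error terms are $O(\delta(tv^2+|\nabla\tilde u|^2/t))$. This is the desired inequality for $\tilde u$ at $x$. The Hessians of these upper barriers are locally uniformly bounded. So $u_+$ is locally semiconcave, and the inequality holds wherever $u_+$ is twice differentiable.
\end{proof}

\begin{prop}\label{prop:gap}
There is $\delta_0>0$, depending only on $N$, with the following property. On $M$ there are a function $u\le u_0$ with $u\approx u_0$ and $|\nabla u|\lesssim1$, a function $E$, and a vector field $X$, such that
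\[
v^2+|\nabla\log u|^2\lesssim E\lesssim u^{-2},\qquad |X-\nabla\log u|\lesssim\tau E^{1/2},
\]
and such that every Lipschitz $\varphi\ge0$ satisfies
\begin{equation}\label{eq:gap}
c\int\varphi E\le\int\bangle{\nabla\varphi,X}+C\int_{\{\tau\ge\delta_0\}}\varphi u^{-2}.
\end{equation}
\end{prop}
\begin{proof}
Apply Lemma \ref{lemm:barrier} with $\delta=4\delta_0$, and put $l_\pm=\log u_\pm$. The singular part of $\nabla^2u_+$ is nonpositive, so the inequality of the lemma holds between measures. Multiply it by $\varphi/u_+$ and integrate by parts, using $|\Div b_+|\lesssim v|\nabla u_+|+u_++\delta|A|$. Since $\Ric_N>0$, for small $\delta_0$ we get
\begin{equation}\label{eq:oneside}
c\int\varphi\,(v^2+|\nabla l_+|^2)\le\int\bangle{\nabla\varphi,b_+\nabla l_+}
\end{equation}
whenever $\varphi$ is supported in the set of the lemma. The same holds for the other side.

Let $k$ be smooth, even and convex, with $k(s)=|s|/2$ for $|s|\ge1$. On $\{\tau<4\delta_0\}$ set
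\begin{gather*}
\log u=\tfrac12(l_++l_-)-k(l_+-l_-),\qquad m_\pm=\tfrac12\mp k'(l_+-l_-),\\
E=v^2+\sum_\pm m_\pm|\nabla l_\pm|^2,\qquad X=\sum_\pm m_\pm b_\pm\nabla l_\pm.
\end{gather*}
These do not depend on the sign of $\nu$, and they obey the stated pointwise bounds. Apply \eqref{eq:oneside} to $\varphi m_+$, apply its analogue to $\varphi m_-$, and add. With $Y=\nabla l_+-\nabla l_-$, the derivatives of $m_\pm$ contribute
\[
-\varphi k''\bangle{Y,b_+\nabla l_+-b_-\nabla l_-}\le\varphi k''\big(-|Y|^2+C\delta_0|Y|(|Y|+E^{1/2})\big)\le C\delta_0^2\varphi E,
\]
which can be absorbed. This proves \eqref{eq:gap} for $\varphi$ supported in $\{\tau<4\delta_0\}$.

On that set $|\nabla\tau|\lesssim1/u_0$. Cut $X$ off between $\tau=\delta_0$ and $\tau=2\delta_0$, and redefine $E=u^{-2}$ on $\{\tau\geq\delta_0\}$. Between $\tau=2\delta_0$ and $\tau=3\delta_0$, patch $u$ to a Lipschitz function comparable to $u_0$, which exists by \eqref{eq:pack}. All new errors lie in $\{\tau\ge\delta_0\}$ and have the allowed size.
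\end{proof}

From now on we use $u$ in place of $u_0$. Fix a small $\delta>0$. A point is \emph{active} if $\tau\ge\delta$. Let $\cN$ be a net in the active set; its elements are the \emph{nodes}. Take $\varphi=\chi^2u^{2-n}$ in \eqref{eq:gap}, where $\chi$ is a cutoff equal to $1$ on $\{\tau\le\delta\}$ and to $0$ on $\{\tau\ge2\delta\}$. The term containing $\nabla u^{2-n}$ is at most $C\delta\varphi E$. Hence
\begin{equation}\label{eq:flux}
\cM:=\int_{\{\tau<\delta\}}Eu^{2-n}\lesssim_\delta\int_{\{\delta\le\tau\le2\delta\}}u^{-n}.
\end{equation}

\section{Good nodes}\label{sec:good}
We begin with a covering lemma, which will be used twice.

\begin{lemm}\label{lemm:cluster}
Given $p_i\in N$ and $s_i\in(0,r_*]$ for $1\le i\le k$, put
\[
\rho(p)=\min\{r_*,\ \min_i(s_i+d(p,p_i))\}.
\]
For $L\ge10$ there are at most $2k$ disjoint annuli $\{La<d(\cdot,q)<b/L\}$, with $b\le r_*$, such that:
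\begin{enumerate}
\item for each annulus, every number $s_i+d(q,p_i)$ is at most $a$ or at least $b$, and the first case occurs;
\item the complement of the annuli is covered by $C_L(k+1)$ balls $B_{\rho(p)/2}(p)$.
\end{enumerate}
\end{lemm}
\begin{proof}
For a nonempty set $J$ of indices let
\[
a_J=\max_{i,j\in J}(s_j+d(p_i,p_j)),\qquad b_J=\min\Big\{r_*,\min_{i\in J,\,j\notin J}(s_j+d(p_i,p_j))\Big\}.
\]
Two sets with $b_J>L^2a_J$ are nested or disjoint, since otherwise $b_J\le a_{J'}$ and $b_{J'}\le a_J$. So there are at most $2k$ of them. Each defines an annulus, centered at some $p_i$ with $i\in J$. At any point $p$ of this annulus, $J=\{j:s_j+d(p,p_j)\le2\rho(p)\}$. Hence the annuli are disjoint.

For dyadic $t\le r_*$ choose nested maximal $t$-separated subsets $P_t$ of $\{p_i\}$. Let $t_i$ be the largest $t$ with $p_i\in P_t$. Put $H=100L$. Consider the points $p$ for which $\rho(p)>r_*/(4L)$, or for which some $p_i\in B_{H\rho(p)}(p)$ has $s_i$ or $t_i$ in $[\rho(p)/H,H\rho(p)]$. They are covered as in (2).

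Let $p$ be any other point, $\rho=\rho(p)$, and $J=\{j:s_j+d(p,p_j)\le4L\rho\}$. Then $s_j<\rho/H$ for $j\in J$. The centers indexed by $J$ are within $4\rho/H$ of each other. Otherwise, for the dyadic $t\in[\rho/H,2\rho/H)$, there would be two points of $P_t$ near $p$, and one of them would have $t\le t_i\le9L\rho$. Thus $a_J\le5\rho/H$ and $b_J\ge3L\rho$, so $p$ lies in the annulus of $J$.
\end{proof}

The next estimate uses no area bound.

\begin{lemm}\label{lemm:L4}
If $M$ is stable in $B_{2R}(p)$ and $\ell\le R\le r_*$, then
\[
\int_{B_R(p)}v^4\lesssim_\delta\frac{R^{n-3}}{\ell}+\frac1{R^2}\int_{B_{2R}(p)\cap\{\tau<\delta,\ u\le\ell\}}E.
\]
\end{lemm}
\begin{proof}
Let $\varphi$ be the linear cutoff between $B_R(p)$ and $B_{2R}(p)$. By \eqref{eq:SSY}, $\int v^4\varphi^6\lesssim R^{-2}\int v^2\varphi^4$. On $\{\tau<\delta,u\le\ell\}$ use $v^2\lesssim E$. Elsewhere Young's inequality leaves us to bound $R^{-4}\int\varphi^2$.

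By \eqref{eq:pack}, the set $\{u>\ell\}$ contributes at most $CR^{n-3}/\ell$. Let $H$ be large. On $\{u\le\ell,\ R\varphi\le Hu\}$ the contribution is at most $H^2R^{-6}\int u^2\lesssim H^2R^{n-5}\ell$, again by \eqref{eq:pack}. At the remaining points, $\tau\ge\delta$ and $R^{-4}\varphi^2\le H^{-4}u^{-4}\varphi^6$. There $\varphi$ is comparable on the balls in \eqref{eq:mean}. So this part is at most $C_\delta H^{-4}\int v^4\varphi^6$, and can be absorbed.
\end{proof}

For dyadic $\ell$, put $\cN_\ell=\{x\in\cN:\ell\le u(x)<2\ell\}$, and define a measure on $M$ by
\[
d\mu_\ell=\mathbf 1_{\{\tau<\delta\}}\min\{u/\ell,\ell/u\}^{1/4}\,Eu^{2-n}\,d\cH^n.
\]
Then $\sum_\ell\mu_\ell(M)\lesssim\cM$. Let $\sigma>0$ be a small dimensional constant, to be fixed in Section \ref{sec:blowup}.

\begin{defi}\label{defi:good}
A node $x\in\cN_\ell$ is \emph{$(K,\Lambda)$-good} if $\ell\le r_*/\Lambda^2$ and:
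\begin{enumerate}
\item either $M$ is stable in $B_{\Lambda\ell}(x)$, or there is a point $q$ such that $M$ is stable in $B_{\Lambda\ell}(x)\setminus\bar B_{\ell/\Lambda}(q)$ and $u\lesssim\ell/\Lambda+d(\cdot,q)$;
\item $\mu_\ell(B_{R\ell}(x))\le KR^\sigma\,\#(\cN_\ell\cap B_{R\ell}(x))$ for all dyadic $R\in[1,\Lambda]$.
\end{enumerate}
The other nodes are \emph{bad}.
\end{defi}

\begin{lemm}\label{lemm:bad}
There are at most $C\cM/K+C_\Lambda(1+I)$ bad nodes.
\end{lemm}
\begin{proof}
At most $C_\Lambda$ nodes have $\ell>r_*/\Lambda^2$.

Fix $\ell$ and $R$. Cover $N$ by balls $B$ of radius $R\ell/2$ whose triples have bounded overlap. If (2) fails at a node in $B$, then $\#(\cN_\ell\cap B)\le\mu_\ell(3B)/(KR^\sigma)$. Summing over $B$, $R$ and $\ell$, we see that (2) fails at no more than $C\cM/K$ nodes.

For (1), go through the dyadic radii $s\le r_*$ in increasing order, starting where all balls are stable. At each radius, keep selecting balls $B_s(p)$ such that $M$ is unstable in $B_s(p)$ minus the closures of the balls already selected. These unstable sets are disjoint, so we select at most $I$ balls $B_{s_i}(p_i)$. For every $p$ and every dyadic $s\le r_*$, the hypersurface is then stable in $B_s(p)\setminus\bigcup_{s_i\le s}\bar B_{s_i}(p_i)$.

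Apply Lemma \ref{lemm:cluster} to these balls. It follows that $M$ is stable in each $B_{\rho(p)/8}(p)$, and in $B_{b/10}(q)\setminus\bar B_a(q)$ for each annulus. Each selected ball is unstable, so $u\lesssim\rho$ by Lemma \ref{lemm:reach}. If $\rho(x)\ge8\Lambda\ell$, the first alternative of (1) holds. Otherwise $\ell\approx_\Lambda\rho(x)$. Choose $L$ large in terms of $\Lambda$. Then the second alternative holds if $x$ lies in an annulus. Each of the $C_L(I+1)$ covering balls contains at most $C_\Lambda$ of the remaining nodes.
\end{proof}

\section{Blowing up at good nodes}\label{sec:blowup}

\begin{prop}\label{prop:blowup}
There are $\Theta_0$ and $\delta_1$, depending only on $N$, with the following property. Let $\delta\le\delta_1$ and $K,L\ge1$, and let $\Lambda$ be large depending on $\delta,K,L$.
\begin{enumerate}
\item If $n\le6$, there are no $(K,\Lambda)$-good nodes.
\item If $n=7$, every $(K,\Lambda)$-good node $x$ satisfies $|M\cap B_r(x)|\le\Theta_0r^7$ for $r\le Lu(x)$. Moreover, there is a node $y$ with
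\[
2u(x)\le u(y)\le C_\delta u(x),\qquad d(x,y)\le C_\delta u(x),
\]
where $C_\delta$ depends only on $N$ and $\delta$.
\end{enumerate}
\end{prop}

We argue by contradiction. Let $x_j\in M_j$ be $(K,\Lambda_j)$-good with $\Lambda_j\to\infty$. Rescale so that $\ell=1$, with $x_j$ at the origin. We pass to subsequences freely. If the points $q_j$ of Definition \ref{defi:good} exist and stay bounded, let $q$ be their limit. Otherwise $M_j$ is stable in balls exhausting $\RR^{n+1}$, and we put $q_j=q=0$. Until the end of \S\ref{sub:reg}, constants may depend on the sequence, but not on $j$ or on the radius $R$.

By Lemma \ref{lemm:reach}, the parts of $M_j$ where $u$ is bounded below converge smoothly, with multiplicity one. Let $\Sigma\subset\RR^{n+1}$ be the component of the limit containing $0$. It is embedded, two-sided and stable. It is not flat, since $x_j$ is active. We do not yet know that it is complete or has locally finite area.

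The functions $u$ converge locally uniformly, and the sets $\Sigma\cap\bar B_R\cap\{u\ge\eps\}$ are compact. Take weak limits of $E$ and $X$, and the upper limit of $\tau$. Then \eqref{eq:pack}, \eqref{eq:mean} and Proposition \ref{prop:gap} hold on $\Sigma$, with $v=|A|$ and with compactly supported test functions.

\subsection{A Poincar\'e inequality}
In this subsection $r=d(\cdot,q_j)$.

\begin{lemm}\label{lemm:growth}
For every $\ell>0$ and $R\ge1$,
\[
\limsup_{j\to\infty}\int_{M_j\cap\{1/R<r<R\}\cap\{u\le\ell\}}Eu^{-1/2}\lesssim_\ell R^{n-3+2\sigma}.
\]
\end{lemm}
\begin{proof}
Let $\mathsf n(R)$ and $\mathsf m(R)$ be the upper limits of $\#(\cN_1\cap B_R)$ and $\mu_1(B_R)$. Packing gives $\mathsf n(R)\lesssim R^{n+1}$, and goodness gives $\mathsf m(R)\lesssim R^\sigma\mathsf n(2R)$. Cover each dyadic shell $\{r\approx s\}$ by boundedly many balls with stable doubles. Lemma \ref{lemm:L4} yields
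\[
\limsup_j\int_{\{1<r<R\}}v^4\lesssim\sum_{1\le s\le R}\big(s^{n-3}+s^{-2}\mathsf m(Cs)\big).
\]
By \eqref{eq:mean}, the left side controls $\mathsf n$, up to a bounded term and a bounded change of radius. So a bound $\mathsf n(R)\lesssim R^\beta$ improves to one with exponent $\max\{n-3+\sigma,\beta+\sigma-2\}$. After three steps, $\mathsf m(R)\lesssim R^{n-3+2\sigma}$, and the displayed integral is $O(R^{n-3+\sigma})$.

On $\{\tau<\delta,u\le\ell\}$, the integrand is bounded by a multiple of the density of $\mu_1$. On the active set it is bounded by a multiple of $u^{3/2}(\tau/u)^4$. By \eqref{eq:mean}, it only remains to treat active points with $r\le1$. If $M_j$ is stable there, apply Lemma \ref{lemm:L4} once more. If not, then $u\lesssim s$ on $\{r\approx s\}$. Lemma \ref{lemm:L4} at scale $s$ bounds the contribution of this shell by $Cs^{3/2}(s^{n-4}+s^{-2}s^{3/4})$. This is summable over dyadic $s\le1$.
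\end{proof}

Let $\eta_\eps$ be a cutoff that vanishes for $u\le\eps$ and equals $1$ for $u\ge2\eps$. Lemma \ref{lemm:growth} gives
\begin{equation}\label{eq:cap}
\int_{\Sigma\cap B_R}|\nabla\eta_\eps|^2=o(\eps^{1/2})\qquad(\eps\to0).
\end{equation}
These cutoffs justify the integrations on $\Sigma$ below.

\begin{lemm}\label{lemm:poincare}
Let $f_j$ be locally Lipschitz on $M_j$, with $|\nabla f_j|^2\lesssim Eu^{-1/2}\mathbf 1_{\{u\le\ell\}}$ for some $\ell$. Suppose that $f_j\to f$ locally uniformly on $\Sigma$. Then there is a constant $\bar f$ such that
\[
\int_{\Sigma\cap B_R}(f-\bar f)^2\lesssim R^{n-1+3\sigma}\qquad(R\geq1).
\]
\end{lemm}
\begin{proof}
Put $\psi_1=(1+r)^{-(n-3+3\sigma)/2}$ and $\Omega_j=M_j\cap\{1/R_j<r<R_j\}$. If $R_j\to\infty$ slowly enough, then $\Omega_j$ is stable and $\int_{\Omega_j}|\nabla f_j|^2\psi_1^2\le C$. We may also assume that the ambient curvature is $o(r^{-2})$ on $\Omega_j$. We omit the resulting errors, which are absorbed at each step.

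Write $\vartheta=|\nabla r|^2\in[0,1]$ and $\beta=(n-2)/2$. Since $\Delta\log r=(n-2\vartheta)/r^2$, every $G\in H_0^1(\Omega_j)$ satisfies Hardy's inequality
\begin{equation}\label{eq:hardy}
\int|\nabla G|^2\ge\int\big(\beta(n-2\vartheta)-\beta^2\vartheta\big)\frac{G^2}{r^2}\ge\beta^2\int\frac{G^2}{r^2}.
\end{equation}
Write $f_j=\phi_j+h_j$, with $\phi_j$ harmonic and $h_j\in H^1_0(\Omega_j)$. Test the equation for $\phi_j$ with $h_j\psi_1^2$. As $r|\nabla\log\psi_1|\le(n-3+3\sigma)/2<\beta$, we obtain
\begin{equation}\label{eq:dirichlet}
\int_{\Omega_j}\big(|\nabla\phi_j|^2+h_j^2/r^2\big)\psi_1^2\le C.
\end{equation}

We claim that $w=|\nabla\phi_j|$ tends to zero locally in $L^2$ away from $q$. With $\kappa=1/(n-1)$, the Bochner formula and the refined Kato inequality give
\[
w\Delta w\ge\kappa|\nabla w|^2-\tfrac{n-1}{n}|A|^2w^2.
\]
Put $s_\infty=(5-n)/2-2\sigma$ and $\psi_2=r^{1+\sigma}(1+r^\sigma)^{-(1+\sigma-s_\infty)/\sigma}$. The slope $s=r\psi_2'/\psi_2$ lies in $[s_\infty,1+\sigma]$, and $rs'=O(\sigma)$. Let $\zeta$ be a cutoff and $G=w\psi_2\zeta$. Multiply the Bochner inequality by $\psi_2^2\zeta^2$, use stability for $G$, and integrate by parts. Apart from terms containing $\nabla\zeta$, the result is
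\[
\Big(\frac1n+\kappa\Big)\int|\nabla G|^2+\int\big(\kappa\Delta\log\psi_2-(1-\kappa)|\nabla\log\psi_2|^2\big)G^2\le0.
\]
By \eqref{eq:hardy}, the left side is at least the integral of $G^2/r^2$ times
\[
\Big(\frac1n+\kappa\Big)\big(\beta(n-2\vartheta)-\beta^2\vartheta\big)+\kappa s(n-2\vartheta)-(1-\kappa)s^2\vartheta+O(\sigma).
\]
This is affine in $\vartheta$. Take $\sigma=0$ and $s\in[(5-n)/2,1]$. At $\vartheta=0$ the expression is at least $\beta+3\kappa n/2$. At $\vartheta=1$ it equals
\[
\frac{n-2}{n-1}\Big(\frac{(2n-1)(n-2)}{4n}+s(1-s)\Big),
\]
which is positive for $3\le n\le7$. For $n=7$ the bracket is at least $65/28-2$. We fix $\sigma<1/10$ so small that positivity persists. Young's inequality for the terms containing $\nabla\zeta$ now gives
\[
\int w^2\psi_2^2\zeta^2/r^2\lesssim\int w^2\psi_2^2|\nabla\zeta|^2.
\]
Let $\zeta$ cut off on the first and last dyadic shells of $\Omega_j$. There $\psi_2^2/r^2\lesssim R_j^{-\sigma}\psi_1^2$, so the right side tends to zero by \eqref{eq:dirichlet}. This proves the claim.

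Since $\Sigma\setminus\{q\}$ is connected, $\phi_j$ converges on it to a constant $\bar f$. Apply Fatou's lemma to the bound for $h_j$ in \eqref{eq:dirichlet}.
\end{proof}

\subsection{Regularity of the limit}\label{sub:reg}

\begin{lemm}\label{lemm:thick}
For every $\ell>0$ and $R\ge1$ we have $|\Sigma\cap B_R\cap\{u\le\ell\}|\lesssim_\ell R^{n-1+3\sigma}$.
\end{lemm}
\begin{proof}
Apply Lemma \ref{lemm:poincare} to the coordinates of $(1-\eta_\ell)\nu$. This gives a constant vector $\bar f$. If $\bar f=0$ we are done.

Suppose that $\bar f\ne0$. Let $\gamma$ be the sine of the angle between $\nu$ and $\bar f$. Then $|\bar f|\gamma\le|(1-\eta_\ell)\nu-\bar f|$, so $\int_{\Sigma\cap B_R}\gamma^2=o(R^n)$. The function $\bangle{\nu,\bar f}$ is a Jacobi field, and $|Ay|^2\le\frac{n-1}n|A|^2|y|^2$ for tangent vectors $y$. This gives Schoen's inequality \cite{SS}
\[
\gamma\Delta\gamma+|A|^2\gamma^2\ge|A|^2/n\qquad\text{where }\gamma>0.
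\]
For $0<k\le1/(2n)$, stability with the test function $(\gamma-k)_+\varphi$ yields
\[
\int_{\{\gamma>k\}}(1-k/\gamma)|A|^2\varphi^2\le2n\int(\gamma-k)_+^2|\nabla\varphi|^2.
\]
Since $|\nabla\gamma|\le|A|$, for $k'>k$ we get
\[
\int|\nabla(\gamma-k')_+|^2\varphi^2\le\frac{2nk'}{k'-k}\int(\gamma-k)_+^2|\nabla\varphi|^2.
\]
By \eqref{eq:cap}, this inequality and the Michael--Simon inequality \cite{MS} are valid with cutoffs $\varphi$ supported in Euclidean balls. De Giorgi's iteration over levels in $[k/2,k]$ now applies, as in \cite{Bellettini}. It shows that $\gamma\le k$ on $B_{R/2}$ once $R^{-n}\int_{B_R}\gamma^2\le c(n,k)$. No area bound is needed, because the measure of each superlevel set is controlled by the integral at the preceding level. Thus $\gamma\equiv0$, so $\Sigma$ is flat, a contradiction.
\end{proof}

By Lemma \ref{lemm:thick} and \eqref{eq:pack}, $\Sigma$ has locally finite area. By \eqref{eq:cap} it is stationary in $\RR^{n+1}$. Fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Given $p\in\RR^{n+1}$, put
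\[
\zeta_r(x)=r^2\int_{|x-p|/r}^\infty s\chi(s)\,ds.
\]
Then $\zeta_r$ is supported in $\bar B_r(p)$, and $|\nabla\zeta_r|^2\lesssim\zeta_r\lesssim r^2$. For $f\ge0$, the usual proof of the monotonicity formula gives
\begin{equation}\label{eq:mono}
\frac{d}{dr}\Big(r^{-n}\int_\Sigma f\,\chi(|x-p|/r)\Big)\ge-r^{-n-1}\int_\Sigma\bangle{\nabla\zeta_r,\nabla f}.
\end{equation}

Take $f=(-\log u)_+$. It is locally square integrable by Lemmas \ref{lemm:poincare} and \ref{lemm:thick}. Also $|\nabla f|^{5/2}\lesssim Eu^{-1/2}\mathbf 1_{\{u\le1\}}$ is locally integrable. Hence $\int_{B_r(p)}|\nabla f|^{5/2}=O(r^{n-9/4})$ as $r\to0$, for all $p$ outside an $\cH^{n-9/4}$-null set. At such a point $\int_{B_r(p)}|\nabla f|=O(r^{n-9/10})$, so \eqref{eq:mono} shows that $r^{-n}\int_{B_r(p)}f$ stays bounded. But if $p\in\bar\Sigma\setminus\Sigma$, then $f\to\infty$ uniformly near $p$, and the density at $p$ is at least one. Therefore $\cH^{n-2}(\bar\Sigma\setminus\Sigma)=0$. By Proposition \ref{prop:SS}, $\bar\Sigma$ is smooth, apart from isolated points when $n=7$.

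\subsection{A universal area bound}
From here on, constants again depend only on $N$.

\begin{lemm}\label{lemm:persist}
For all $p\in\RR^{n+1}$, $r>0$ and $\eps\in(0,1)$,
\[
|\Sigma\cap B_r(p)|\lesssim r^n,\qquad|\Sigma\cap B_r(p)\cap\{u\le\eps r\}|\lesssim\eps r^n.
\]
\end{lemm}
\begin{proof}
Let $F(t)=(e^{-t/12}-1)_+^3$ and $w=F(\log u)$. Then $F'\le0\le F''$, and both $|F'|$ and $(F'')^2/|F'|$ are $O(u^{-1/4}\mathbf 1_{\{u\le1\}})$. Put
\[
J(r)=r^{-n}\int_{\Sigma\cap B_r(p)}w,\qquad\Theta(r)=r^{-n}|\Sigma\cap B_r(p)|.
\]
Lemma \ref{lemm:poincare} for $w$, together with Lemma \ref{lemm:thick}, shows that $J(r)\to0$ as $r\to\infty$.

Let $r\ge1$ and take $\varphi=|F'|\zeta_r$ in \eqref{eq:gap}. We have $|F'|\nabla\log u=-\nabla w$ and $-\bangle{\nabla\log u,X}\lesssim\tau^2E$. Therefore
\[
\int\bangle{\nabla\zeta_r,\nabla w}+c\int|F'|\zeta_rE\le C\int|F'||\nabla\zeta_r|\tau E^{1/2}+F''\zeta_r\tau^2E+|F'|\zeta_r\tau^4u^{-2}.
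\]
Use Young's inequality and $E\lesssim u^{-2}$, and then \eqref{eq:mean}, \eqref{eq:SSY} and stability:
\[
\int\bangle{\nabla\zeta_r,\nabla w}\le C\int_{B_r(p)\cap\{u\le1\}}(\tau/u)^2+r^2(\tau/u)^4\le Cr^{n-2}\Theta(Cr).
\]
By \eqref{eq:pack}, $\Theta(s)\lesssim s+J(s)$ for $s\ge1$. Integrating \eqref{eq:mono} from $r$ to $\infty$ gives
\[
J(r/2)\lesssim\int_r^\infty s^{-3}\Theta(Cs)\,ds\lesssim r^{-1}+r^{-2}\sup_{s\ge r}J(s).
\]
The supremum is finite, so it can be absorbed. Hence $J(r)\lesssim1/r$ for $r\ge r_1(N)$, and so
\[
|\Sigma\cap B_r(p)\cap\{u\le1/2\}|\lesssim r^{n-1}\qquad(r\ge r_1).
\]
The same argument applies to every dilation of $\Sigma$, with the same constants. This proves the second bound for $\eps\le1/(2r_1)$. Adding \eqref{eq:pack} gives the first bound, and with it the second for the remaining $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:blowup}]
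By Lemma \ref{lemm:persist} and Proposition \ref{prop:SS}, $\Sigma$ has tangent cones at infinity, and they are stable and smooth away from the origin. If one of them were a hyperplane, the convergence would be smooth at the origin and $\Sigma$ would be flat. So they are not flat. For $n\le6$ this contradicts Simons' theorem \cite{Simons}, which proves (1).

Let $n=7$. Outside a large ball, $\bar\Sigma$ is smooth and $|A|=O(1/|x|)$. We claim that $u\ge c'|x|$ there, for some $c'>0$. Consider a graphical sheet of size comparable to $R=|x|$. Where $u<c''R$, with $c''$ small, we have $\tau<\delta_0$. At such points $\Div X\le0$ and $|X-\nabla\log u|=O(1/R)$. Thus $(\log(c''R/u))_+$ is a subsolution of an equation $\Delta f=\Div Y$ with $|Y|=O(1/R)$. The set $\bar\Sigma\setminus\Sigma$ is removable, since it has zero capacity. The $L^2$ mean of this subsolution is bounded by Lemma \ref{lemm:persist}. The local boundedness theorem \cite[Theorem 8.17]{GT} proves the claim.

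Let $Z$ be the Hausdorff limit of the $M_j$ with $\bar\Sigma$ removed. We show that $Z$ is bounded, by Frankel's argument \cite{Frankel}. Suppose not. By the claim and Lemma \ref{lemm:reach}, the angle between $z\in Z$ and $\Sigma\cap\partial B_{|z|}$ has a positive lower limit as $z\to\infty$. Rescale along a sequence realizing this lower limit. We obtain a cone with minimal link $\Gamma\subset S^7$ and a limit $Z_\infty$ of $Z$. On $Z_\infty\setminus\{0\}$, the function $\theta(z)=d_{S^7}(z/|z|,\Gamma)$ attains a positive minimum at some $z_\infty$.

Vary a shortest geodesic to $\Gamma$ by parallel fields. This gives a smooth $0$-homogeneous function $\tilde\theta\ge\theta$ near $z_\infty$, with equality at $z_\infty$. Its gradient is nonzero, and its Hessian has negative trace on the tangent plane of its level set. Near $z_\infty$, the set $Z_\infty$ is a Hausdorff limit of minimal hypersurfaces. On these, $\tilde\theta+|z-z_\infty|^4$ has local minima converging to $z_\infty$. The Laplacian is nonnegative at such a minimum, which is a contradiction.

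So for large $R$, the $M_j$ converge to $\Sigma$ smoothly and with multiplicity one in $B_{2R}\setminus B_R$. The first variation formula bounds $|M_j\cap B_R|$ by a constant times the area in this annulus. Lemma \ref{lemm:persist} and monotonicity now give the area bound in (2), with $\Theta_0$ depending only on $N$.

Finally, we claim that there is $c_2=c_2(N)>0$ such that, for $R\ge(c_2\delta)^{-1}$, some $y\in\Sigma\cap B_R$ satisfies $|A|(y)\ge c_2/R$ and $u(y)\ge c_2R$. If not, rescale a sequence of counterexamples by $R$ and pass to a limit, using Lemma \ref{lemm:persist} and Proposition \ref{prop:SS}. If the limit is flat in $B_1$, the convergence is smooth at the origin. This contradicts $\sup_{B_C}|A|\gtrsim\delta$, because $R\delta\to\infty$. Otherwise $|A|$ is bounded below on an open set of smooth convergence, and by Lemma \ref{lemm:persist} so is $u$ at some point of that set. This proves the claim.

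Take $\delta_1\le c_2^2/2$, and fix $R$ large depending on $\delta$. Then $y$ is a limit of active points of $M_j$ with $u\approx R$. A node near such a point has the properties in (2). So (2) holds at $x_j$ for large $j$, which completes the proof.
\end{proof}

\section{Proof of Theorems \ref{theo:betti} and \ref{theo:curv}}\label{sec:proofs}
Embed $N$ isometrically in a Euclidean space. Let $M'\subset M$ be a compact domain with smooth, possibly empty, boundary. Averaging the Morse inequalities over height functions, as in Chern--Lashof \cite{ChernLashof}, gives
\begin{equation}\label{eq:CL}
\sum_ib_i(M';\mathbf F)\lesssim\int_{M'}v^n+\int_{\partial M'}(1+|A_{\partial M'}|)^{n-1}.
\end{equation}
Here $A_{\partial M'}$ is the second fundamental form of $\partial M'$ in $N$. We also note that $v^n\lesssim Eu^{2-n}$ and $v^n\lesssim u^{-n}$.

\subsection{The case $n\le6$}
Fix a small $\delta\le\delta_1$. By \eqref{eq:flux}, $\cM\lesssim\#\cN$. For any $K$ we can choose $\Lambda$ so that every node is bad. Lemma \ref{lemm:bad} then gives
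\[
\#\cN\le C\,\#\cN/K+C_\Lambda(1+I).
\]
Taking $K$ large, we get $\int_Mv^n\lesssim\cM+\#\cN\lesssim1+I$. Both theorems follow from this and \eqref{eq:CL}.

\subsection{Conical points}
Let $n=7$. Let $\cC$ be the set of nonflat stable minimal cones in $\RR^8$ that are smooth and embedded away from $0$ and have area at most $2^8\Theta_0$ in $B_1$. Their links are connected \cite{Frankel}. By Proposition \ref{prop:SS}, a sequence of links subconverges smoothly. The multiplicity is one, since the sheets over a two-sided limit are ordered. The limit is not an equator, by Allard's theorem. Thus $\cC$ is compact.

Call $x\in M$ \emph{conical with vertex $p$} if $r=d(p,x)\le\eps^2r_*$ and the following holds in normal coordinates $z$ at $p$, rescaled by $1/r$. The set $M\cap\{\eps<|z|<1/\eps\}$ is a single graph over a cone in $\cC$, with scale invariant $C^3$ norm at most $\eps$.

The cones in $\cC$ are analytic, so $A$ vanishes on no open subset of them. By compactness we can fix $\delta\le\delta_1$ such that, for all small $\eps$,
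\begin{equation}\label{eq:conical}
u\approx d(p,\cdot)\quad\text{and}\quad\tau>2\delta\qquad\text{on }M\cap\{4\eps<|z|<1/(4\eps)\}.
\end{equation}
The implicit constants do not depend on $\eps$. We fix $\eps$ small enough for \S\ref{sub:top}.

Let $S$ be a net in the set of active points that are not conical. By \eqref{eq:flux} and \eqref{eq:conical},
\begin{equation}\label{eq:MS}
\cM\lesssim\#S.
\end{equation}

\subsection{Counting the points of $S$}
Let $\Theta(p,r)=e^{Cr}r^{-7}|M\cap B_r(p)|$ be the monotone area ratio.

\begin{lemm}\label{lemm:regular}
Given $C_1$, there is $L$ with the following property. Suppose that
\[
\Theta(p,Lr)\le2^8\Theta_0,\qquad\Theta(p,Lr)-\Theta(p,r/L)<1/L.
\]
Suppose also that some node $y\in B_{C_1r}(p)$ with $r/C_1\le u(y)\le C_1r$ is $(K,\Lambda)$-good for some $K$ and some $\Lambda\ge L$. Then every point of $S\cap B_{3r}(p)$ lies in $B_{r/2}(p)$ and has $u\le r/2$.
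\end{lemm}
\begin{proof}
Rescale a sequence of counterexamples by $r$, with $L\to\infty$. The limit is a stationary cone. By Definition \ref{defi:good}(1) and Proposition \ref{prop:SS}, it is stable, and it is smooth outside a countable set. By dilation invariance it is smooth away from $0$.

Near the limit of the nodes $y$, it is nonflat and has multiplicity one. Its link is connected, so it is a cone in $\cC$ with multiplicity one. Allard's theorem shows that the convergence is smooth away from $0$. Hence any sequence of nonconical points in $B_3$ tends to $0$. Along such a sequence $u\to0$, by Lemma \ref{lemm:reach}, because the vertex is singular. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:count}
We have $\#S\lesssim1+I$.
\end{prop}
\begin{proof}
Let $C_1$ be large in terms of $C_\delta$, and take $L$ from Lemma \ref{lemm:regular}. Let $K$ be arbitrary. Choose $\Lambda\ge L$ so large that Proposition \ref{prop:blowup} holds with $2C_1L$ in place of $L$.

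Given $x\in S$, start at a node $y_0$ near $x$ with $u(y_0)\approx u(x)$. While $y_i$ is good, let $y_{i+1}$ be the node given by Proposition \ref{prop:blowup}(2). The values $u(y_i)$ grow geometrically, so we reach a bad node $y(x)$. Moreover $d(x,y_i)\le C_1u(y_i)$ for all $i$. We will show that each bad node $y$ equals $y(x)$ for at most $C_*$ points $x$, with $C_*$ independent of $K$ and $\Lambda$.

Let $y(x)=y$, and consider the dyadic radii $r$ with $u(x)\le r\le CC_1u(y)$. Call $r$ \emph{regular for $x$} if the hypotheses of Lemma \ref{lemm:regular} hold with $p=x$. Apart from boundedly many of the largest radii, one of the good nodes $y_i$ lies at scale $r$ as in that lemma. Its area bound gives $\Theta(x,Lr)\le2^8\Theta_0$. By monotonicity, at most $D=D(L,\Theta_0,C_1)$ of these radii are irregular for $x$.

Now let $S'$ be a set of such points $x$. Let $r$ be the least dyadic number for which $S'$ has diameter at most $2r$ and $u\le r$ on $S'$. By Lemma \ref{lemm:regular} and the minimality of $r$, the radius $r$ is irregular for every $x\in S'$. Boundedly many points of $S'$ have $u>r/2$. The rest split into boundedly many sets of diameter at most $r$. Repeat the argument with each of these sets. Every round uses a new irregular radius for each surviving point, so the process stops after at most $D$ rounds. This gives $C_*=C^{D+1}$.

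By Lemma \ref{lemm:bad} and \eqref{eq:MS},
\[
\#S\le C_*\big(C\,\#S/K+C_\Lambda(1+I)\big).
\]
Choose $K$ large.
\end{proof}

\subsection{Removing the conical annuli}\label{sub:top}
Apply Lemma \ref{lemm:cluster} to the pairs $(x,u(x))$ with $x\in S$, taking its parameter $L$ large in terms of $\eps$. Let $\rho$ be the resulting function. We claim that
\begin{equation}\label{eq:urho}
u\approx\rho\quad\text{on the active set},
\end{equation}
with constants independent of $\eps$. The bound $u\lesssim\rho$ follows from \eqref{eq:pack}. The reverse bound is clear at nonconical points. If $y$ is conical, then \eqref{eq:conical} gives an active point $y'$ with $u(y')\le u(y)/2$ and $d(y,y')\lesssim u(y)$. Since $u$ has a positive minimum on $M$, repeating this step leads to a nonconical point. This proves \eqref{eq:urho}.

Consider one of the annuli, with center $q$, and suppose that it contains an active point $y$. Put $r=d(y,q)$, so that $u(y)\approx r$. By Lemma \ref{lemm:cluster}(1), no point of $S$ has size and distance from $q$ both comparable to $r$. Hence $y$ is conical, with some vertex $p$.

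Apply \eqref{eq:urho} to the points of $M$ at distance about $\eps r$ from $p$. We find $x\in S$ with $u(x)+d(x,p)\lesssim\eps r$. By Lemma \ref{lemm:cluster}(1), this point lies in $\bar B_a(q)$. So $d(p,q)\lesssim\eps r$. For small $\eps$, it follows that $M$ is transverse to $\partial B_t(q)$ for $t\in[r/2,2r]$. Each of these intersections consists of active points and, after rescaling, is close to a link from $\cC$.

We can therefore continue through the whole annulus. Inside it, $M$ is a product $\Gamma\times(0,1)$ with $\Gamma$ a link from $\cC$. There $|A|\lesssim1/d(\cdot,q)$, and the part within distance $t$ of $q$ has area $O(t^7)$.

Remove these products from $M$, and call the rest $M'$. By Proposition \ref{prop:count}, we have removed at most $C(1+I)$ products. By Lemma \ref{lemm:cluster}(2) and \eqref{eq:urho}, the active part of $M'$ is covered by $C(1+I)$ balls, on each of which $\int u^{-7}\lesssim1$ over the active set. Together with \eqref{eq:MS}, this gives
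\[
\int_{M'}v^7\lesssim1+I.
\]
Each component of $\partial M'$ contributes a bounded amount to \eqref{eq:CL}. The links from $\cC$ have bounded Betti numbers. The Mayer--Vietoris sequence now bounds $\sum_ib_i(M;\mathbf F)$ by $C(1+I)$. Finally, each removed product has bounded area and contributes $O(t^{-7})$ to $|\{|A|>t\}|$. This completes the proof of Theorems \ref{theo:betti} and \ref{theo:curv}.\qed

\appendix
\section{Stable minimal hypersurfaces}\label{app}

\begin{prop}[\cite{SSY}]
If $M$ is two-sided and stable in an open set, then for Lipschitz $\varphi$ compactly supported there,
\begin{equation}\label{eq:SSY}
\int v^4\varphi^2\lesssim\int v^2(|\nabla\varphi|^2+\varphi^2).
\end{equation}
In $\RR^{n+1}$ this holds with $v=|A|$ and without the last term.
\end{prop}
This follows by testing stability with $v\varphi$ and using Simons' inequality $v\Delta v+|A|^2v^2\ge c|\nabla v|^2-Cv^2$. For $n=7$, the Euclidean estimate extends across isolated singularities, since $\int_{B_s}|A|^2=O(s^5)$ near them.

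\begin{prop}[\cite{SS}]\label{prop:SS}
Let $n\le7$ and let $U\subset\RR^{n+1}$ be open. Let $\Sigma\subset U$ be an embedded, two-sided, stable minimal hypersurface of locally finite area, with $\cH^{n-2}(U\cap\bar\Sigma\setminus\Sigma)=0$. Then $\bar\Sigma$ is smooth in $U$ if $n\le6$, and smooth outside a discrete set if $n=7$.

A sequence of such hypersurfaces with uniform local area bounds, in metrics converging smoothly to the Euclidean one, has a subsequence converging to such a hypersurface with integer multiplicities. Near regular points of the limit, the convergence is smooth, with finitely many sheets.
\end{prop}

\end{document}
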